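\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bd}{\partial}
\DeclareMathOperator{\gr}{gr}

\title{From thin cuts to $\R$--trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If a finitely generated non-amenable group can be cut in two along sets of arbitrarily small exponential growth rate, then it acts on an $\R$--tree with amenable arc stabilizers, or minimally on the circle with amenable stabilizers of quadruples. In every other non-amenable group, separating sets grow exponentially at a definite rate.
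\end{abstract}

\maketitle

\section{Introduction}

Small separating sets tend to be arranged in a tree. For the cut points of a Peano continuum this goes back to Whyburn \cite{WHY}, and Bowditch \cite{BOW} made it a tool of group theory. Papasoglu and Swenson \cite{PS1} treated arbitrary continua and also their cut pairs. Unlike cut points, two cut pairs may cross. They showed that crossing pairs form cyclically ordered sets, called necklaces, and that the necklaces are points of an $\R$--tree. In this way they obtained splittings of CAT(0) groups from cut pairs \cite{PS2} and from finite cuts \cite{PS3} of the boundary.

Behind this work lies a question that does not mention boundaries: if a small set separates a Cayley graph, does the group act on a tree with small stabilizers? Stallings \cite{STA} answered it for finite sets, and Papasoglu \cite{PAP} for lines in finitely presented groups, where surface groups are exceptions. Dunwoody and Swenson \cite{DS} treated virtually polycyclic subgroups. Margolis \cite{MAR} treated coarse Poincar\'e duality spaces with three essential complementary components, a hypothesis which prevents crossing.

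Bensaid, Genevois and Tessera proposed to measure a separating set by its growth alone. They proved that a one-ended hyperbolic group which is coarsely separated by a family of subexponential growth splits over a virtually cyclic group or is virtually a surface group \cite{BGT1}. They also proved that a right-angled Artin group which is so separated splits over an abelian group \cite{BGT2}.

In this paper we consider all finitely generated non-amenable groups. Write $\gr(A)$ for the exponential growth rate of a subset $A$ of such a group $G$. We show (Theorem \ref{T:main}) that at least one of the following holds.
\begin{itemize}
\item[(a)] $G$ acts by isometries on an $\R$--tree, without a global fixed point and with amenable arc stabilizers.
\item[(b)] $G$ acts minimally on the circle, and the elements which map each of two given disjoint closed arcs into itself always generate an amenable subgroup. In particular the pointwise stabilizer of any four points is amenable.
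\item[(c)] There is $c>0$ such that every coarsely separating family has growth rate at least $c$, and every $U\subset G$ satisfies
\[\gr(\bd U)\ \ge\ \min\{c,\ \gr(U),\ \gr(G-U)\}.\]
\end{itemize}
So the result covers every subexponential growth function, and small exponential ones too. We deduce that (c) holds for $\mathrm{Out}(F_n)$ with $n\ge3$ and for mapping class groups in genus at least $3$. A separate short argument gives (c) for infinite Kazhdan groups.

Alternative (b) cannot be omitted, as hyperbolic triangle groups show. We do not prove that the action in (b) is Fuchsian, and we claim nothing about the stabilizers in (a) beyond amenability.

The plan follows \cite{PS1}: we collect crossing cuts into necklaces and then arrange the necklaces in a tree. The combinatorics of crossing cuts is that of minimum cuts in finite graphs \cite{DKL,BEN}. The difficulty is that our cuts are infinite, so there is no evident notion of a smallest one. We weigh the boundary of a cut with a slowly varying function, and divide by a small power of a quantity which measures how well a random walk sees both sides. The weight is built from random walks on all the non-amenable subgroups of $G$. This forces the stabilizers of a minimal cut to be amenable.

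\section{Preliminaries}

Throughout, $G$ is a non-amenable group with a finite symmetric generating set $S$ not containing $1$. We write $d$ for the word metric and $|x|=d(1,x)$. For $U\subset G$, let $\bd U$ be the set of pairs $(x,s)\in G\times S$ such that exactly one of $x,xs$ lies in $U$. We regard such a pair as located at $x$. A sum over $\bd U$ is a sum over these pairs, and
\[\gr(A)=\limsup_{R\to\infty}\tfrac1R\log\bigl(1+|A\cap B(1,R)|\bigr).\]

\begin{Def}
A family $\cZ$ of subsets of $G$ \emph{coarsely separates} $G$ if there is $L$ with the following property. For every $D$ there is $Z\in\cZ$ such that the complement of the $L$--neighborhood of $Z$ has two components, each containing a point at distance at least $D$ from $Z$. The \emph{growth rate} of $\cZ$ is
\[\limsup_{R\to\infty}\tfrac1R\log\ \sup_{Z\in\cZ,\,x\in G}|Z\cap B(x,R)|.\]
\end{Def}

We recall Kesten's theorem \cite{KES}. If a finite set $F\ni1$ generates a non-amenable group, then convolution by the uniform measure $\mu_F$ has norm less than $1$ on $\ell^2(G)$. (If $F$ is not symmetric, apply the theorem to $\check\mu_F*\mu_F$.)

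Let $\mu$ be the uniform measure on $S\cup\{1\}$, and write its norm as $e^{-\lambda_0}$, so that $\lambda_0>0$. Let $(w_k)$ be the random walk with law $\mu$. The walk $(yw_k)$ visits $x$ at most $C_0e^{-\lambda_0d(x,y)}$ times on average, where $C_0=(1-e^{-\lambda_0})^{-1}$.

\begin{Def}
Let $0<\lambda<\lambda_0$. A set $U\subset G$ is \emph{$\lambda$--thin} if $\sum_{\bd U}e^{-\lambda|x|}<\infty$. In this case the walk almost surely crosses $\bd U$ only finitely often. We put
\[h_U(y)=\mathbb P(yw_k\in U\text{ for all large }k),\qquad v_U=h_U(1-h_U).\]
We call $U$ a \emph{cut} if $h_U$ is neither identically $0$ nor identically $1$.
\end{Def}

The function $h_U$ is harmonic and is finitely additive in $U$, and $h_{gU}(gy)=h_U(y)$. For a cut, $0<h_U<1$ everywhere, and $h_U$ is not constant because $h_U(w_k)$ tends to $0$ or $1$ almost surely. Every nonnegative harmonic function satisfies the Harnack inequality $h(yg)\le(|S|+1)^{|g|}h(y)$. Finally, $v_U(y)$ is at most the probability of ever crossing $\bd U$, so
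\begin{equation}\label{E:cross}
v_U(y)\le C_0\sum_{\bd U}e^{-\lambda_0d(y,x)}.
\end{equation}

\begin{Lem}\label{L:l2}
If $U$ is $\lambda$--thin then $\sum_xe^{-\lambda|x|}\bigl(h_U(x)-1_U(x)\bigr)^2<\infty$.
\end{Lem}
\begin{proof}
On $\ell^2(G,e^{-\lambda|x|})$ the Markov operator $P$ has norm at most $e^{\lambda/2-\lambda_0}<1$. The function $P1_U-1_U$ is bounded and supported on $\bd U$, so it lies in this space. Hence so does $h_U-1_U=\sum_{k\ge0}P^k(P1_U-1_U)$.
\end{proof}

\begin{Lem}\label{L:exist}
If {\rm(c)} fails then $G$ has a $\lambda$--thin cut for every $\lambda\in(0,\lambda_0)$.
\end{Lem}
\begin{proof}
It is enough to find such cuts for arbitrarily small $\lambda$. Suppose first that $\gr(\bd U)<\lambda<\min\{\lambda_0,\gr(U),\gr(G-U)\}$. Then $U$ is $\lambda$--thin. If $h_U\equiv0$, Lemma \ref{L:l2} gives $\gr(U)\le\lambda$. If $h_U\equiv1$, it gives $\gr(G-U)\le\lambda$. So $U$ is a cut.

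Now let $\cZ$ be a coarsely separating family of growth rate less than $\lambda$. Given $D$, let $x_1,x_2$ be points as in the definition, and let $U$ be the component containing $x_1$. Then $|\bd U\cap B(x,R)|\le Ce^{\lambda'R}$ for all $x$ and $R$, where $\lambda'<\lambda$ and $C$ do not depend on $D$. So $U$ is $\lambda$--thin. For large $D$, a walk starting at $x_1$ or $x_2$ crosses $\bd U$ with probability less than $1/2$. Thus $h_U(x_1)>1/2>h_U(x_2)$.
\end{proof}

From here until Theorem \ref{T:main} we assume that $G$ has $\lambda$--thin cuts for all $\lambda\in(0,\lambda_0)$.

\section{Minimal cuts}

List as $F_0=S\cup\{1\},F_1,F_2,\dots$ the finite subsets of $G$ which contain $1$ and generate non-amenable subgroups. Let $m_i$ be a convolution power of $\mu_{F_i}$ whose norm on $\ell^2(G)$ is at most $2^{-i-3}$.

\begin{Lem}\label{L:kernel}
There is $a>0$ such that for every $n$ there is a positive function $f=f_n$ on $G$ with the following properties:
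\begin{enumerate}
\item $f(1)\ge1$, and $f$ decays exponentially, at a rate depending on $n$;
\item $f(gx)\le e^{a|g|}f(x)$ for all $g,x\in G$;
\item $m_i*f\le f/2$ for all $i\le n$.
\end{enumerate}
\end{Lem}
\begin{proof}
The measure $M=2(m_0+\dots+m_n)$ has norm at most $1/2$. Put $f=\sum_{k\ge0}M^{*k}$. If $M$ is supported in $B(1,R)$, then $f(x)\le\sum_{k\ge|x|/R}2^{-k}$, which gives (1). The inequality $M*f\le f$ gives (3). It also gives $f(x)\ge2m_0(s)f(s^{-1}x)$ for $s\in S$. This implies (2) with a constant independent of $n$.
\end{proof}

Put $K=\max\{1,2a/\lambda_0\}$. Fix $n\ge K$ and let $\eta=1/n$, so that $K\eta\le1$ and $a\eta\le\lambda_0/2$. For $U\subset G$ and $y\in G$ we define
\[\|U\|_y=\sum_{\bd U}f(y^{-1}x)^\eta,\]
and call $U$ \emph{admissible} if this is finite. By (2), changing $y$ or translating $U$ by an element $g$ alters $\|U\|_y$ by a bounded factor. In particular
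\begin{equation}\label{E:inv}
e^{-a\eta|g|}\,\|U\|_1\le\|gU\|_1\le e^{a\eta|g|}\,\|U\|_1.
\end{equation}
Since $f(x)^\eta\ge e^{-a\eta|x|}$, admissible sets are $(\lambda_0/2)$--thin. By (1), a $\lambda$--thin set is admissible when $\lambda$ is small. So admissible cuts exist, and for these we put
\[\Psi(U,y)=\frac{\|U\|_y}{v_U(y)^{K\eta}}.\]

\begin{Lem}
The infimum of $\Psi$ is positive.
\end{Lem}
\begin{proof}
Let $r$ be the distance from $y$ to $\bd U$. Then $\|U\|_y\ge e^{-a\eta r}$, and \eqref{E:cross} gives $v_U(y)\le C_0e^{-\lambda_0r/2}\|U\|_y$. Therefore
\[\Psi(U,y)=\|U\|_y^{1-K\eta}\Bigl(\frac{\|U\|_y}{v_U(y)}\Bigr)^{K\eta}\ge e^{-a\eta r}\bigl(e^{\lambda_0r/2}/C_0\bigr)^{K\eta}\ge1/C_0.\qedhere\]
\end{proof}

As $\Psi(gU,gy)=\Psi(U,y)$, we may choose an admissible cut $U_n$ with
\[\Psi(U_n,1)\le e^{\eta^2}\inf\Psi.\]

\begin{Lem}\label{L:min}
The cut $U=U_n$ has the following properties.
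\begin{enumerate}
\item Every admissible cut $V$ satisfies $\|V\|_1\ge e^{-\eta^2}v_V(1)^{K\eta}\,\|U\|_1$.
\item Let $i\le n$, and let $z_j$ be a random element with law $m_i^{*j}$. For all $y\in G$,
\[\E\,v_U(yz_j)\le3\cdot2^{-j/K}e^{a|y|}\,v_U(1).\]
\item $v_U(1)$ is bounded below by a positive constant independent of $n$.
\end{enumerate}
\end{Lem}
\begin{proof}
Part (1) is the inequality $\Psi(V,1)\ge e^{-\eta^2}\Psi(U,1)$, together with $v_U\le1$.

For (2), put
\[\phi(y)=\frac1{\|U\|_1}\sum_{\bd U}f(x)^\eta\,\frac{f(y^{-1}x)}{f(x)}.\]
By Lemma \ref{L:kernel} we have $\phi(y)\le e^{a|y|}$ and $\sum_gm_i(g)\phi(yg)\le\phi(y)/2$. Concavity of $t\mapsto t^\eta$ gives $\|U\|_y/\|U\|_1\le\phi(y)^\eta$. Combining this with $\Psi(U,y)\ge e^{-\eta^2}\Psi(U,1)$ and raising to the power $1/\eta$, we get
\[v_U(y)^K\le e^\eta\,v_U(1)^K\phi(y).\]
Hence $\E\,v_U(yz_j)^K\le e\cdot2^{-j}e^{a|y|}v_U(1)^K$, and (2) follows from Jensen's inequality.

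For (3), take $i=0$ and $y=1$, and fix $j$ with $3\cdot2^{-j/K}<1/2$. By symmetry assume $h_U(1)\le1/2$. The length of $z_j$ is bounded independently of $n$. So if $h_U(1)$ is below a certain constant, the Harnack inequality gives $h_U(z_j)\le1/2$. Since $h_U$ is harmonic, we then have
\[\E\,v_U(yz_j)\ge\tfrac12\E\,h_U(z_j)=\tfrac12h_U(1)\ge\tfrac12v_U(1),\]
which contradicts (2).
\end{proof}

We now let $n$ tend to infinity along a non-principal ultrafilter. Consider the Boolean algebra of sequences $V=(V_n)$ of subsets of $G$ which is generated by the sequences $(gU_n)$, $g\in G$. For $V$ in this algebra put
\[h_V(y)=\lim h_{V_n}(y),\qquad v_V=h_V(1-h_V),\qquad\|V\|=\lim\frac{\|V_n\|_1}{\|U_n\|_1}.\]
By \eqref{E:inv}, $\|\cdot\|$ is $G$--invariant. The sequences with $h_V\equiv0$ form an invariant ideal. Let $\cA$ be the quotient algebra. We write $V^*$ for the complement of $V\in\cA$, and $U$ for the image of $(U_n)$.

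The functions $h_V$ are defined for $V\in\cA$. They are harmonic, additive in $V$, equivariant, and everywhere positive when $V\ne0$. By Lemma \ref{L:min}(3), $U\neq0,1$. By Lemma \ref{L:min}(1), every representative of an element $V\ne0,1$ has $\|V\|\ge1$.

\begin{Def}
An element $V\ne0,1$ of $\cA$ is \emph{minimal} if it has a representative with $\|V\|=1$. We write $\cM$ for the set of minimal elements. The \emph{corners} of $V,W\in\cA$ are $V\cap W$, $V\cap W^*$, $V^*\cap W$ and $V^*\cap W^*$. We say that $V$ and $W$ \emph{cross} if all four corners are nonzero.
\end{Def}

The set $\cM$ contains $U$, and is invariant under $G$ and under complements.

\begin{Prop}\label{P:small}
Let $V\in\cA$.
\begin{enumerate}
\item If $V\ne0$ then $\sup h_V=1$.
\item If $v_V$ is bounded below by a positive constant on a subsemigroup $\Gamma$ of $G$, then $\Gamma$ generates an amenable group.
\end{enumerate}
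\end{Prop}
\begin{proof}
Write $V$ as a Boolean combination of $g_1U,\dots,g_kU$. Then $\min(h_V,1-h_V)\le\sum_l\min(h_{g_lU},1-h_{g_lU})$, so $v_V(y)\le2\sum_lv_U(g_l^{-1}y)$. By Lemma \ref{L:min}(2), for every $i$ we have $\E\,v_V(z_j)\to0$ as $j\to\infty$.

If $\sup h_V=t<1$, taking $i=0$ gives $\E\,v_V(z_j)\ge(1-t)h_V(1)$, so $V=0$. This proves (1). If $\Gamma$ generates a non-amenable group, then some $F_i$ lies in $\Gamma\cup\{1\}$. So $z_j\in\Gamma\cup\{1\}$ for this $i$, which proves (2).
\end{proof}

\section{Necklaces}

The next two lemmas are standard for minimum cuts of finite graphs \cite{DKL,BEN}. The second plays the part of the cyclic decompositions of \cite{PS1}.

\begin{Lem}\label{L:corner}
If $V,W\in\cM$ cross, then their corners lie in $\cM$. If $V_1,V_2,V_3\in\cM$, then at least one of
\[V_1^*\cap V_2^*\cap V_3^*,\quad V_1\cap V_2\cap V_3^*,\quad V_1\cap V_2^*\cap V_3,\quad V_1^*\cap V_2\cap V_3\]
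is zero.
\end{Lem}
\begin{proof}
Take representatives of norm $1$. Counting edges gives
\[\|V\cap W\|+\|V^*\cap W^*\|\le\|V\|+\|W\|=2.\]
Each term on the left is at least $1$, so both equal $1$. The other two corners are treated in the same way.

An edge which leaves one of the four displayed sets lies in some $\bd V_i$. An edge which joins two of them lies in two of the $\bd V_i$. So the four norms sum to at most $3$, and they cannot all be at least $1$.
\end{proof}

\begin{Lem}\label{L:cyclic}
Let $V_1,\dots,V_m\in\cM$, $m\ge2$, be such that each $V_j$ with $j>1$ crosses an earlier one. Then the atoms of the algebra they generate can be ordered cyclically so that the unions of atoms lying in $\cM$ are exactly the proper nonempty arcs.
\end{Lem}
\begin{proof}
Suppose that a partition of $1$ into at least four nonzero pieces is ordered cyclically, with all proper arcs in $\cM$. Then no $V\in\cM$ \emph{alternates}, that is, there are no four distinct pieces in cyclic order which meet $V,V^*,V,V^*$ respectively. Otherwise take an arc containing just the first and second of the four, and an arc containing just the second and third. Together with $V$ they contradict Lemma \ref{L:corner}. It therefore suffices to find an order in which all arcs lie in $\cM$.

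For $m=2$ this is Lemma \ref{L:corner}. Suppose we have such an order and that $V\in\cM$ crosses one of its arcs. Mark each atom $+$, $-$ or $\pm$ according as it lies in $V$, lies in $V^*$, or meets both. Since $V$ does not alternate, at most two atoms are marked $\pm$.
\begin{itemize}
\item If there are none, $V$ is an arc.
\item If there is one, the other atoms form a run of $+$ followed by a run of $-$. Both runs are nonempty because $V$ crosses an arc.
\item If there are two, the atoms on one side between them are all $+$, and those on the other side are all $-$.
\end{itemize}
In each case we can cut the atoms marked $\pm$ in two and order the halves so that $V$ becomes an arc. Call its endpoints $e$ and $e'$.

There are old division points on both sides of $\{e,e'\}$. Given an old division point $c\ne e,e'$, choose an old division point $b$ on the other side. The arc from $b$ to $c$ crosses $V$. By Lemma \ref{L:corner}, the arcs from $c$ to $e$ and from $c$ to $e'$ lie in $\cM$. So all the new arcs lie in $\cM$.
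\end{proof}

\begin{Def}
A \emph{wall} is a pair $\{gU,gU^*\}$, $g\in G$, and its two members are its \emph{sides}. A \emph{class} is an equivalence class of walls under the relation generated by crossing. A class with more than one wall is a \emph{necklace}. We write $\cC_x$ for the class of the wall $\{xU,xU^*\}$.
\end{Def}

The order in Lemma \ref{L:cyclic} is unique up to reversal, and it is refined when a wall is added. So a necklace determines a countable cyclically ordered set $E$ of division points. Each arc with distinct endpoints in $E$ is a nonzero element of $\cA$. The stabilizer of the necklace acts on $E$, preserving or reversing the order.

\begin{Prop}\label{P:circle}
If there is only one class, then {\rm(b)} holds.
\end{Prop}
\begin{proof}
The class is a necklace, since otherwise $v_U$ would be constant, contrary to Proposition \ref{P:small}. The arcs generate $\cA$. For $y\in G$, the function $V\mapsto h_V(y)$ defines a probability measure $\nu_y=y\nu_1$ on the space of ultrafilters of $\cA$.

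This measure has no atoms. If it had, let $z$ be an atom of $\nu_1$ of largest mass. The function $y\mapsto\nu_y(z)=\nu_1(y^{-1}z)$ is harmonic and attains its maximum, so it is a positive constant. This contradicts Proposition \ref{P:small}(1) for a nonzero $V$ not belonging to $z$.

Place $E$ in $\R/\Z$ so that each arc $V$ has length $h_V(1)$. As there are no atoms, $E$ is dense. So $G$ acts on the circle by homeomorphisms. We now regard $\nu_y$ as a measure on the circle, so that $\nu_1$ is Lebesgue measure.

We claim that $G$ fixes no point. Otherwise cut the circle at the fixed point and identify the result with $[-\frac12,\frac12]$. By harmonicity,
\[t=\sum_s\mu(s)\,\epsilon_s\,s^{-1}(t),\]
where $\epsilon_s=\pm1$ records whether $s$ preserves orientation. Since $\nu_1=\sum_s\mu(s)s^{-1}\nu_1$, we also have $\int t^2\,dt=\sum_s\mu(s)\int s^{-1}(t)^2\,dt$. By strict convexity, $\epsilon_ss^{-1}(t)=t$ for all $s$ and $t$. So $G$ preserves $\nu_1$, which contradicts Proposition \ref{P:small}(1).

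Suppose there is a proper nonempty closed invariant set, and let $I$ be a longest complementary arc. As above, $\nu_y(I)$ is constant in $y$. The complement of $I$ is not a point, so it contains an arc with endpoints in $E$. This again contradicts Proposition \ref{P:small}(1). Thus the action is minimal.

Finally let $I_1,I_2$ be disjoint nondegenerate closed arcs. Choose an arc $V$ with endpoints in $E$ which contains $I_1$ and misses $I_2$. If $\gamma I_k\subset I_k$ for $k=1,2$, then $\nu_\gamma(I_k)\ge\nu_\gamma(\gamma I_k)=\nu_1(I_k)$. So $v_V(\gamma)\ge\nu_1(I_1)\nu_1(I_2)$. These elements $\gamma$ form a semigroup, and Proposition \ref{P:small}(2) applies.
\end{proof}

From now until Theorem \ref{T:main} we assume that there is more than one class. Put $c_0=\min\{h_U(1),h_{U^*}(1)\}$.

Let $\cC\ne\cC'$ be classes. A wall of $\cC$ and a wall of $\cC'$ have exactly one zero corner. So exactly one side of the first wall contains a side of the second. This side is unchanged if the second wall is replaced by a wall crossing it, so it depends only on $\cC'$. We say that it \emph{faces} $\cC'$. The sides in $\cC$ which do not face $\cC'$ are disjoint from the sides in $\cC'$ which do not face $\cC$. Note that
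\begin{equation}\label{E:face}
h_V(x)\ge c_0\quad\text{whenever }V\text{ faces }\cC_x.
\end{equation}

\begin{Def}
For $\cC\ne\cC'$, let $H(\cC,\cC')$ be the set of $x\in G$ such that $\cC_x\ne\cC$ and, for each wall of $\cC$, the same side faces $\cC_x$ and $\cC'$. We call this set a \emph{cell} of $\cC$. A \emph{half-space} is a cell or the complement of a cell.

Two subsets of $G$ are \emph{nested} if one of their four corners is empty. A subset is \emph{thick} if it contains arbitrarily large balls.
\end{Def}

The cells of $\cC$ partition $\{x:\cC_x\ne\cC\}$. The cell $H(\cC,\cC')$ is the one which contains the elements $x$ with $\cC_x=\cC'$.

\begin{Lem}\label{L:cells}
\begin{enumerate}
\item $H(\cC,\cC')\cup H(\cC',\cC)=G$, and any two half-spaces are nested.
\item A half-space which contains $x$ but not $y$ is contained in $H(\cC_y,\cC_x)$.
\item Every half-space is thick.
\item Let $H_1\subsetneq H_2\subsetneq H_3$ be half-spaces, let $x,y\in G$, and let $\Gamma$ be a subsemigroup of $G$. Suppose that for each $\gamma\in\Gamma$ one of $\gamma x,\gamma y$ lies in $H_1$ and the other lies outside $H_3$. Then $\Gamma$ generates an amenable group.
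\end{enumerate}
\end{Lem}
\begin{proof}
(1) Let $x\notin H(\cC,\cC')$. If $\cC_x=\cC$ then $x\in H(\cC',\cC)$. Otherwise some side $V$ in $\cC$ faces $\cC_x$ but not $\cC'$. Every side in $\cC'$ which faces $\cC$ contains $V$, and so it faces $\cC_x$. Hence $x\in H(\cC',\cC)$ again. It follows that every other cell of $\cC$ lies in $H(\cC',\cC)$, and symmetrically. This gives nestedness.

(2) Let $H$ be such a half-space, belonging to a class $\cC$. If $\cC=\cC_y$, then $H$ is the cell of $\cC_y$ containing $x$. If not, $H$ is disjoint from $H(\cC,\cC_y)$. So it lies in $H(\cC_y,\cC)$, and this cell contains $x$.

(3) Let $V$ be a side in $\cC'$ which does not face $\cC$, and suppose $h_V(x)>1-c_0$. Then $V$ meets both $xU$ and $xU^*$, and so does every side in $\cC$ which faces $\cC'$. Therefore $x\in H(\cC,\cC')$. The set of such $x$ is thick, by Proposition \ref{P:small}(1) and the Harnack inequality for $1-h_V$. Likewise, let $V$ be a side in $\cC$ which does not face $\cC'$. By \eqref{E:face}, the thick set $\{h_V>1-c_0\}$ misses $H(\cC,\cC')$.

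(4) Taking complements if necessary, assume that $H_2$ is a cell of a class $\cC$. We claim that $G-H_3$ lies in another cell of $\cC$. This is clear if $H_3$ belongs to $\cC$. Let $H_3$ belong to $\cC'\ne\cC$.

Suppose $H_3$ is a cell. It contains no $x$ with $\cC_x=\cC'$, so $H_2\ne H(\cC,\cC')$. By (1), $H_3=H(\cC',\cC)$ and $G-H_3\subset H(\cC,\cC')$.

Suppose $G-H_3$ is a cell. It is disjoint from $H_2$ and is not its complement, so by (1) it is not $H(\cC',\cC)$. Hence it lies in $H(\cC,\cC')$, which is therefore different from $H_2$. This proves the claim.

By \eqref{E:face}, there is now a side $V$ in $\cC$ with $h_V\ge c_0$ on $H_2$ and $h_{V^*}\ge c_0$ on $G-H_3$. By the Harnack inequality $v_V$ is bounded below on $\Gamma$, and Proposition \ref{P:small}(2) applies.
\end{proof}

\section{Group actions on trees}

We consider unordered partitions $\{W,G-W\}$ of $G$ into two nonempty \emph{sides}, with the topology coming from $2^G$. They form a locally compact space. The set of partitions which separate $x$ from $y$ is compact and open. Every orbit meets one of the finitely many such sets with $x=1$ and $y\in S$. So every nonempty closed invariant set of partitions contains a minimal one.

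Let $\Omega$ be a closed set of pairwise nested partitions. Those which separate $x$ from $y$ form a compact set $\Omega(x,y)$, linearly ordered by inclusion of the sides containing $x$. A \emph{block} of $\Omega$ is a nonempty open and closed interval in some $\Omega(x,y)$. Blocks form a basis of $\Omega$. Two blocks meet in a block or not at all. A \emph{block} of $\R$ is a nondegenerate compact interval.

Levitt \cite{LEV} obtains isometric actions from non-nesting ones by finding an invariant measure. Our actions may be nesting. We use the following dichotomy, whose proof imitates the construction of Haar measure.

\begin{Lem}\label{L:haar}
Let $X$ be $\R$, or a set $\Omega$ as above without isolated points. Let a group act minimally on $X$; if $X=\Omega$, we mean $G$ with its natural action. Then one of the following holds.
\begin{enumerate}
\item[(i)] Some block has a translate inside every nonempty open set.
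\item[(ii)] There is an invariant positive function on blocks which is additive under subdivision.
\end{enumerate}
\end{Lem}
\begin{proof}
For blocks $I,J$, let $N_J(I)$ be the supremum of the number of translates of $J$ in $I$ with disjoint interiors. If it is infinite, a sequence of translates of $J$ shrinks to a point, and minimality gives (i). So assume that it is always finite.

The function $N_J$ is invariant. If $I$ is cut into two blocks $I_1,I_2$, then
\[0\le N_J(I)-N_J(I_1)-N_J(I_2)\le1.\]
Let $J_k$ be blocks shrinking to a point. The orbit of this point meets the interior of each block infinitely often, so $N_{J_k}(I)\to\infty$ for every $I$. Fix a block $I_0$. By minimality and compactness, $I$ can be cut into finitely many blocks, each lying in a translate of $I_0$, and conversely. So the ratio $N_{J_k}(I)/N_{J_k}(I_0)$ stays bounded away from $0$ and $\infty$. Its limit along an ultrafilter satisfies (ii).
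\end{proof}

In case (i), let $J$ be the given block, and let $A$ be the group generated by the elements $\gamma$ with $\gamma J\subset J$. We note that
\begin{equation}\label{E:overlap}
g\in A\quad\text{whenever the interiors of }J\text{ and }gJ\text{ meet.}
\end{equation}
Indeed we can choose $\gamma$ with $\gamma J\subset J\cap g^{-1}J$, and then both $\gamma$ and $g\gamma$ map $J$ into itself.

\begin{Lem}\label{L:stab}
The stabilizer of a cell is amenable.
\end{Lem}
\begin{proof}
A cell $H$ determines its class. Suppose it were a cell of both $\cC$ and $\cC'\ne\cC$. It contains no $x$ with $\cC_x=\cC'$, so it is not $H(\cC,\cC')$. By Lemma \ref{L:cells}(1) it is then $H(\cC',\cC)$. But this cell contains elements with $\cC_x=\cC$, which is absurd.

So the stabilizer of $H=H(\cC,\cC')$ preserves $\cC$ and the set of sides in $\cC$ which face $\cC'$. If $\cC$ is a single wall we are done by Proposition \ref{P:small}(2). Let $\cC$ be a necklace.

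For $x\in H$, all the sides facing $\cC'$ contain one and the same side of $\{xU,xU^*\}$. So each cyclic decomposition coming from finitely many walls of $\cC$ has a distinguished atom, namely the intersection of the facing sides. Its function $h$ is at least $c_0$ on $H$. Cutting at these atoms makes $E$ linearly ordered. For $p<q$ in $E$, let $[p,q]\in\cA$ be the arc which misses the distinguished atom.

It suffices to show that a finitely generated subgroup $L$ of the stabilizer which preserves this order is amenable. We claim that
\begin{itemize}
\item[$(*)$] a subsemigroup $\Gamma\subset L$ with $\gamma[p,q]\subset[p',q']$ for all $\gamma\in\Gamma$ generates an amenable group.
\end{itemize}
To see this put $V=[p',q']$. Then $h_V(\gamma)\ge h_{[p,q]}(1)$, and $h_{V^*}(\gamma x)\ge c_0$ for a fixed $x\in H$. So $(*)$ follows from the Harnack inequality and Proposition \ref{P:small}(2).

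If $L$ fixes every point of $E$, it is amenable by $(*)$. Otherwise complete $E$, and fill its jumps with intervals on which $L$ acts affinely. Let $\ell$ be the interior of the convex hull of a nontrivial orbit $Le$. This is a line on which $L$ has no fixed point. By $(*)$, if a compact interval of $\ell$ contains two points of $E$, then the elements mapping it into itself generate an amenable group.

Since $L$ is finitely generated, some compact interval meets every orbit in $\ell$. So $\ell$ contains a minimal closed invariant set. If this set is discrete, $L$ acts on it through $\Z$. The kernel preserves arbitrarily large compact intervals, so $L$ is amenable.

If it is not discrete, collapse its complementary intervals to get a minimal action on $\R$. The preimage of a block is a compact interval containing infinitely many points of $Le$. We apply Lemma \ref{L:haar}. In case (ii), the signed length of $[t,gt]$ is independent of $t$ and defines a homomorphism $L\to\R$. Its kernel acts trivially on $\R$, so it is amenable, and hence so is $L$. In case (i) the group $A$ is amenable. The translates of the interior of $J$ cover the connected space $\R$, so \eqref{E:overlap} gives $L=A$.
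\end{proof}

\begin{Lem}\label{L:discrete}
Let $W\subset G$ be thick with thick complement and amenable stabilizer. Suppose that the translates of $W$ are nested, and that only finitely many of them separate any two given points. Then {\rm(a)} holds, with a simplicial tree.
\end{Lem}
\begin{proof}
The translates of the partition $\{W,G-W\}$ are the edges of a $G$--tree \cite{DUN}. The group $G$ maps equivariantly to its vertices, and the distance $\delta(x,y)$ between images is the number of edges separating $x$ from $y$. Edge stabilizers are amenable.

It remains to show that $\delta$ is unbounded. Let $\delta(x,y)>0$, and let $W'$ be the smallest side containing $x$ among the partitions which separate $x$ from $y$. As $W'$ is thick, it contains $gx$ and $gy$ for some $g$. One of these two points is at distance at least $\delta(x,y)/2$ from $x$. It is then at distance at least $3\delta(x,y)/2$ from $y$.
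\end{proof}

\begin{Prop}\label{P:tree}
If there is more than one class, then {\rm(a)} holds.
\end{Prop}
\begin{proof}
Each cell defines a partition of $G$. Let $\Omega'$ be the set of accumulation points of these partitions. If $\Omega'$ is empty, then a cell satisfies the hypotheses of Lemma \ref{L:discrete}, by Lemmas \ref{L:cells} and \ref{L:stab}. So assume $\Omega'\ne\emptyset$. The set $\Omega'$ is closed and invariant. Its elements are nested with each other and with all half-spaces. We record three properties.

\smallskip
\emph{Sides are thick.} An element of $\Omega'$ is the limit of a strictly monotone sequence. So one of its sides is a strictly increasing union $W=\bigcup H_j$ of half-spaces, and $W$ is thick. Take $x\in H_1$ and $y\notin W$. By Lemma \ref{L:cells}(2), $G-W$ contains the thick set $G-H(\cC_y,\cC_x)$.

\smallskip
\emph{Stabilizers are amenable.} Keep this notation, and let $T$ be a finite set of elements preserving $W$. Choose $j$ such that $H_j$ contains $t^{-1}x$ for all $t\in T$. Then $H_j$ and $tH_j$ both contain $x$ and miss $y$, so one contains the other. Replacing some $t$ by $t^{-1}$, we may assume $tH_j\subset H_j$ for all $t\in T$. The semigroup generated by $T$ then sends $x$ into $H_j$ and keeps $y$ outside $W\supset H_{j+2}$. By Lemma \ref{L:cells}(4), $\langle T\rangle$ is amenable.

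\smallskip
\emph{Lemma \ref{L:cells}(4) holds for sides $W_1\subsetneq W_2\subsetneq W_3$ of elements of $\Omega'$.} Indeed every half-space close enough to $W_2$ lies between $W_1$ and $W_3$, and there are infinitely many of these.

\smallskip
Let $\Omega\subset\Omega'$ be a minimal nonempty closed invariant set. If it has an isolated point then it is a discrete orbit, and Lemma \ref{L:discrete} applies. Otherwise we apply Lemma \ref{L:haar}.

\smallskip
\emph{Case} (ii). The additive function extends to an invariant Radon measure $\nu$ on $\Omega$ with full support. It has no atoms, because each orbit meets each block infinitely often. Put $\delta(x,y)=\nu(\Omega(x,y))$. Since the partitions are nested, this invariant pseudo-metric satisfies the four point condition. So $G$ acts isometrically on an $\R$--tree $T$ spanned by the image of $G$. We use the same letters for elements of $G$ and their images.

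For $Q\in\Omega(x,y)$, let $\tau(Q)$ be the point of $[x,y]$ whose distance from $x$ is the measure of the part of $\Omega(x,y)$ preceding $Q$. This part does not change if $y$ is replaced by another point on the same side of $Q$, and the same holds for $x$ by symmetry. So $\tau\colon\Omega\to T$ is well defined, continuous and equivariant, and it maps $\Omega(x,y)$ onto $[x,y]$ when $\Omega(x,y)\neq\emptyset$.

If $G$ fixed a point $p$, then the distance from $p$ to $\tau(Q)$ would be constant, by minimality. This is impossible on a nondegenerate segment.

Let $L$ fix an arc of $T$ pointwise. Shrinking the arc, we may assume that it lies in some $[x,y]$. Choose $Q_1<Q_2<Q_3$ in $\Omega(x,y)$ which $\tau$ maps to interior points of the arc. Let $W_1\subsetneq W_2\subsetneq W_3$ be their sides containing $x$. The group $L$ preserves the component of $T-\{\tau(Q_1)\}$ which contains $x$. So $Q_1$ separates $x$ from no point of $Lx$, that is, $Lx\subset W_1$. Similarly $Ly$ misses $W_3$. Thus $L$ is amenable, and (a) holds.

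\smallskip
\emph{Case} (i). Let $W_1\subset W_3$ be sides of the two extreme partitions of the block $J$. Take $x\in W_1$ and $y\notin W_3$. If $\gamma J\subset J$, then one of $\gamma^{-1}x,\gamma^{-1}y$ lies in $W_1$ and the other lies outside $W_3$. Since $J$ is infinite, there is a side strictly between $W_1$ and $W_3$. So $A$ is amenable, and in particular $A\ne G$.

Put $Y=AJ$. By \eqref{E:overlap} and minimality, the translates of $Y$ partition $\Omega$ into open sets, and the stabilizer of $Y$ is $A$. By compactness each $\Omega(x,y)$ meets only finitely many of them.

Let $Q\in\Omega-Y$. A partition which lies between two members of a block belongs to that block. So each block $gJ$ with $g\in A$ lies on one side of $Q$. Any two of these blocks are joined by a chain of overlapping ones, by the definition of $A$. Hence all of $Y$ lies on one side of $Q$. So for distinct translates $Y_1,Y_2$ of $Y$, each member of $Y_1$ has a side facing $Y_2$. The non-facing sides in $Y_1$ are disjoint from the non-facing sides in $Y_2$.

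Let $W(Y_1,Y_2)$ be the intersection of the sides in $Y_1$ which face $Y_2$. It contains the non-facing sides in $Y_2$ and misses those in $Y_1$, so it is thick with thick complement. For fixed $Y_1$ these sets are equal or disjoint, and $W(Y_1,Y_2)\cup W(Y_2,Y_1)=G$. So they are pairwise nested.

If $W(Y_1,Y_2)$ separates $x$ from $y$, then $Y_1$ meets $\Omega(x,y)$. Therefore only finitely many of these sets separate two given points. For the same reason, each of them arises from only finitely many $Y_1$. So its stabilizer has a subgroup of finite index inside a conjugate of $A$. Lemma \ref{L:discrete} now applies.
\end{proof}

Lemma \ref{L:exist} and Propositions \ref{P:circle} and \ref{P:tree} together give our main result.

\begin{Thm}\label{T:main}
Let $G$ be a finitely generated non-amenable group. Then at least one of the following holds.
\begin{itemize}
\item[(a)] $G$ acts by isometries on an $\R$--tree, without a global fixed point and with amenable arc stabilizers.
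\item[(b)] $G$ acts minimally on the circle. For any two disjoint nondegenerate closed arcs, the elements mapping each of them into itself generate an amenable subgroup.
\item[(c)] There is $c>0$ such that every coarsely separating family has growth rate at least $c$, and every $U\subset G$ satisfies $\gr(\bd U)\ge\min\{c,\gr(U),\gr(G-U)\}$.
\end{itemize}
\end{Thm}

\section{Applications}

A finitely generated subgroup over which a group splits coarsely separates it \cite[Lemma 2.2]{PAP2}. Quasi-isometries preserve coarse separation by families of subexponential growth. This gives the following.

\begin{Cor}
Let $G'$ be a finitely generated non-amenable group which splits over a finitely generated subgroup $H$ with $\gr(H)=0$ in $G'$. Then every finitely generated group quasi-isometric to $G'$ satisfies {\rm(a)} or {\rm(b)}.
\end{Cor}

No further bound on the growth of $H$ is needed. For instance, $H$ may be any undistorted subgroup of intermediate growth.

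We recall a theorem of Bestvina and Feighn \cite[Theorem 9.5]{BF}. Let a finitely presented group act nontrivially, minimally and stably on an $\R$--tree. Then either it splits over an extension $E$--by--cyclic, where $E$ fixes an arc, or the tree is a line.

\begin{Cor}
Let $G$ be finitely presented and non-amenable, and suppose that all its amenable subgroups are finitely generated. If $G$ is coarsely separated by a family of subexponential growth, then $G$ splits over an amenable subgroup or satisfies {\rm(b)}.
\end{Cor}
\begin{proof}
In case (a), pass to the minimal subtree. Amenable subgroups of $G$ satisfy the ascending chain condition, so the action is stable. The tree is not a line, since otherwise $G$ would be amenable.
\end{proof}

This applies to all non-amenable CAT(0) groups, whose amenable subgroups are finitely generated and virtually abelian \cite{AB}.

\begin{Cor}
The groups $\mathrm{Out}(F_n)$ with $n\ge3$, and the mapping class groups of closed orientable surfaces of genus $g\ge3$, satisfy {\rm(c)}.
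\end{Cor}
\begin{proof}
Every isometric action of one of these groups on an $\R$--tree has a fixed point \cite{CV}, which excludes (a). They have no nontrivial amenable normal subgroup \cite{BH}, so an action as in (b) would be faithful. But a finite group of homeomorphisms of the circle is cyclic or dihedral. The group $\mathrm{Out}(F_n)$ contains $(\Z/2)^3$, and the mapping class group contains $\Z/2\times\Z/(2g+2)$.
\end{proof}

For Kazhdan groups we do not need to discuss actions on the circle.

\begin{Prop}
Every infinite finitely generated group with property {\rm(T)} satisfies {\rm(c)}.
\end{Prop}
\begin{proof}
Such a group is non-amenable. If (c) fails, then for each small $\lambda$ there is a $\lambda$--thin cut $U$, by Lemma \ref{L:exist}. Put
\[Q_\lambda(x,y)=\sum_{g\in G}e^{-\lambda|g|}\bigl(h_U(gx)-h_U(gy)\bigr)^2.\]
This is finite by Lemma \ref{L:l2}, and it is a squared Hilbert space distance. Replacing $x,y$ by $zx,zy$ changes it by a factor of at most $e^{\lambda|z|}$.

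Since $h_U$ is not constant, we may rescale so that $\sum_s\mu(s)Q_\lambda(1,s)=1$. Along a sequence $\lambda\to0$, the kernels then converge to a $G$--invariant conditionally negative definite kernel $Q$. Each $h_U(gw_k)$ is a martingale, so
\[\E\,Q_\lambda(1,w_{k+1})=\E\,Q_\lambda(1,w_k)+\E\,Q_\lambda(w_k,w_{k+1}).\]
In the limit $\E\,Q(1,w_k)=k$. So $Q$ is unbounded, which is impossible for a group with property (T) \cite{BHV}.
\end{proof}

\end{document}
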